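\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\bQ{\overline{\Q}}
\def\O{{\mathcal O}}
\def\CB{{\mathcal B}}
\def\CP{{\mathcal P}}
\def\grq{{\mathfrak q}}
\def\grr{{\mathfrak r}}
\def\grv{{\mathfrak v}}
\def\Gal{{\rm Gal}}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}}
\def\rk{{\rm rk}}
\def\rec{{\rm rec}}
\def\tors{{\rm tors}}
\def\ord{{\rm ord}}
\def\qed{\hfill$\Box$\vspace{2ex}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed}

\title{Rational points are potentially dense on a class of\\ isotrivial elliptic surfaces with totally real singular fibres}
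\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that rational points are potentially dense on the surface $f(t)y^2=x^3+ax+b$ whenever the roots of $f$ are totally real and the $j$-invariant is either a singular modulus or totally real and non-integral. The degree of $f$ is arbitrary, and the same holds for cubic and quartic twists. This establishes Campana's conjecture for these surfaces, which have Kodaira dimension one once $f$ has enough roots.
\end{abstract}

\tableofcontents

\section{Introduction}

An isotrivial elliptic surface $S\to\P^1$ over $\bQ$, with a section, is obtained by twisting a fixed elliptic curve $E$. Its monodromy group is a subgroup of $\Aut(E)$, of order $n\in\{1,2,3,4,6\}$. For $n=2$, $3$, and $4$, respectively, $S$ is birational to
\begin{equation}\label{models}
f(t)\,y^2=x^3+ax+b,\qquad y^2=x^3+b\,f(t)^2,\qquad y^2=x^3+a\,f(t)\,x.
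\end{equation}
If the fibre at infinity is smooth, we may take
\begin{equation}\label{fdef}
f(t)=\prod_{i=1}^k(t-e_i)^{m_i},\qquad 0<m_i<n,\qquad n\mid\deg f,
\end{equation}
where $e_1,\ldots,e_k$ are the points below the singular fibres. Rational points on $S$ are said to be {\it potentially dense} if $S(L)$ is Zariski dense for some number field $L$.

These surfaces are special in the sense of Campana, whose conjecture~\cite{Cam} predicts potential density for all of them. When $\deg f=n$ the surface is rational. When $\deg f=2n$ it is a K3 surface, and potential density is a theorem of Bogomolov and Tschinkel~\cite{BT}. When $\deg f\geq 3n$ it has Kodaira dimension one, and the conjecture is open in general. The geometric method requires a non-torsion multisection of genus at most one, and no general construction of such curves is available in this range. Root numbers give fibres of positive rank on many elliptic surfaces, but only under the parity conjecture (see \cite{Roh,GM,VA}).

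Colliot-Th\'el\`ene and Skorobogatov~\cite[Thm.~3.2]{CTS} have recently obtained Zariski density for a class of genus one fibrations over $\Q$ with arbitrarily many singular fibres, by using the Selmer converse theorem announced in~\cite{OA}. Their fibrations are not isotrivial: the Jacobian has full $2$-torsion, and the singular fibres are of type $I_2$ and lie over points of $\P^1(\Q)$.

Here we prove the following result for isotrivial surfaces.

\begin{theorem}\label{main}
Let $S\to\P^1$ be an isotrivial elliptic surface over $\bQ$, with a section, with smooth fibre $E$, and with monodromy of order $n\in\{2,3,4\}$. Suppose that, in some coordinate on $\P^1$, the points $e_1,\ldots,e_k$ are totally real algebraic numbers. Suppose also that one of the following holds:
\begin{itemize}
\item[\rm (a)] $E$ has complex multiplication;
\item[\rm (b)] $j(E)$ is totally real and is not an algebraic integer;
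\item[\rm (c)] $j(E)$ and $e_1,\ldots,e_k$ are rational.
\end{itemize}
Then rational points on $S$ are potentially dense.
\end{theorem}

Condition (a) is automatic for $n=3,4$. There is no bound on the number of singular fibres, and no hypothesis on torsion points, Selmer groups, or root numbers. Since a Cayley transform takes roots of unity to totally real points, the theorem applies, for example, to
$$
(t^{2m}-1)\,y^2=x^3+x+1\qquad\text{for every } m\geq1.
$$

What we actually prove is that, for every $r\geq1$, there is a number field $L$ over which $S$ is defined and for which
\begin{equation}\label{precise}
\#\{t\in L:\ S_t\text{ is smooth and }\rk\,S_t(L)\geq r\}=\infty.
\end{equation}
For the models (\ref{models}), this field depends on $f$ only through a totally real field containing its roots. That uniformity allows us to pass to bases of higher dimension.

\begin{corollary}\label{arr}
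Let $E:y^2=x^3+ax+b$ satisfy {\rm (a)} or {\rm (b)}, and let $\ell_1,\ldots,\ell_{2k}$ be polynomials of degree one in $t_1,\ldots,t_m$ with totally real coefficients. Then rational points are potentially dense on the variety
$$
\ell_1(t)\cdots\ell_{2k}(t)\,y^2=x^3+ax+b.
$$
\end{corollary}

Theorem~\ref{main} does not settle Campana's conjecture for all isotrivial surfaces. It leaves open monodromy of order $6$, singular fibres in general position, and the remaining $j$-invariants; see Remark~\ref{limits}.

The next section outlines the argument. Its inputs are the theory of CM points on Shimura curves~\cite{Car,Nek,Zh}, modularity and potential modularity of elliptic curves~\cite{BCDT,Win}, and the theorem of Kai, Mimura, Munemasa, Seki, and Yoshino~\cite{KMMSY} on constellations of primes. We use neither a converse theorem nor the Gross--Zagier formula, and our results are independent of~\cite{OA}.

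\section{Method of proof}\label{method}

We first construct a large multiplicative group of twists, all of which have positive rank over one number field. We then show that infinitely many values of $f$ lie in this group.

Let $F$ be a totally real field, let $n\in\{2,3,4\}$, and let $p$ be the prime dividing $n$. Let $B$ be a quaternion algebra over $F$ that is split at exactly one real place, and let $K\subset B$ be a totally imaginary quadratic extension of $F$. We call an abelian variety $A/F$ {\it admissible} if, for some such $B$ and $K$:
\begin{itemize}
\item $A$ is a nonzero Hecke-stable quotient of the Jacobian of a Shimura curve attached to $B^\times/F^\times$ (see \S\ref{CM});
\item when $n>2$, we have $K=F(\mu_n)$, and $A$ is an elliptic curve with an action $\zeta\mapsto[\zeta]$ of $\Z[\mu_n]$ over $K$.
\end{itemize}
For $d\in F^\times$, let $\chi_d:\Gal(\bQ/K)\to\mu_n$ be the Kummer character $\sigma\mapsto\sigma(d^{1/n})/d^{1/n}$. We write $A^{(d)}$ for the corresponding twist, so that for $L\supset K$ we have
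$$
A^{(d)}(L)=\{P\in A(\bQ):\ \sigma P=[\chi_d(\sigma)]P\text{ for all }\sigma\in\Gal(\bQ/L)\}.
$$
The fibres of (\ref{models}) are the curves $E^{(f(t))}$, if we take $[\zeta](x,y)$ to be $(x,\zeta y)$, $(\zeta x,y)$, and $(\zeta^2x,\zeta y)$ in the three cases.

Fix a $\Z$-basis of $\O_F$, and let $\|\cdot\|$ be the maximum norm in this basis. A set $\CP$ of prime elements of $\O_F$ has {\it positive upper density} if
$$
\limsup_{T\to\infty}\frac{\#\{\varpi\in\CP:\|\varpi\|\leq T\}}{\#\{\varpi\in\O_F\text{ prime}:\|\varpi\|\leq T\}}>0.
$$

\begin{theorem}\label{group}
Let $A/F$ be admissible and let $r\geq1$. There exist a finite extension $L/K$ and a set $\CP$ of pairwise non-associate prime elements of $\O_F$, of positive upper density, such that
$$
\rk\,A^{(d)}(L)\geq r
$$
for every $d$ in the subgroup of $F^\times$ generated by $\CP$.
\end{theorem}

The proof occupies Sections 3 and 4. Put $\pi=1-\zeta_n$, where $\zeta_n$ generates $\mu_n$. Since $\chi_d\equiv1\pmod\pi$, a Heegner point on $A^{(d)}$ is congruent modulo $\pi$ to a Heegner point on $A$, multiplied by Euler factors at the primes dividing $d$. Congruences of this kind go back to Heegner and Birch. They were developed by Tian~\cite{Tian}, by Coates, Li, Tian, and Zhai~\cite{CLTZ}, and by Kriz and Li~\cite{KL}, whose work is the closest to ours. These authors obtain twists of rank one over $\Q$ with arbitrarily many prime factors, for particular curves or under hypotheses such as the $2$-indivisibility of an initial Heegner point.

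For a general $A$ the congruence may read $0\equiv0$. This can happen because the initial point is divisible by $\pi$, or because the Euler factors are. We remove both difficulties at the cost of enlarging the field once.
\begin{itemize}
\item We apply $1-g$ to the whole system of CM points, where $g$ is an element of a pro-$\ell$ subgroup of $\Gal(K^{\rm ab}/K)$ with $\ell\neq p$. At suitable primes with Frobenius $g$, the Euler factor is congruent to $2-g-g^{-1}$. It acts invertibly modulo $\pi$ on the resulting points.
\item We divide the whole system by the largest power of $\pi$ that divides all its members, modulo torsion. The Hecke relations survive, and some member is now indivisible. Its conductor determines $L$.
\end{itemize}
Normalizing by a minimal valuation is familiar from the work of Ono and Skinner~\cite{OS} on Fourier coefficients. The use of an auxiliary tower of degree prime to $p$ is familiar from the work of Vatsal~\cite{Vat}.

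For the second step we use the following extension of the theorem of Green and Tao~\cite{GT}.

\begin{theorem}\label{const}{\bf (\cite[Thm.~1.4]{KMMSY})}
Let $\CP$ be a set of prime elements of $\O_F$ of positive upper density, and let $\Sigma\subset\O_F$ be finite. Then there exist $u\in\O_F$ and an integer $v\geq1$ with $u+v\Sigma\subset\CP$.
\end{theorem}

The linear factors of $f$ form a pattern of exactly this shape. In Section 5 we combine Theorems~\ref{group} and~\ref{const} to obtain Theorem~\ref{main} and Corollary~\ref{arr}.

Simultaneous prime values of linear forms were used in the fibration method in~\cite{HSW,CTS}, and for twists over number fields by Koymans and Pagano~\cite{KP}. There they serve to control local solubility or a Selmer group. Here they serve to control the Euler factors of a Heegner point.

\section{A $p$-adic criterion for a twist to have positive rank}

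Throughout Sections 3 and 4, we fix an admissible $A$, together with $B$ and $K$. A hat denotes finite ad\`eles, or the profinite completion in the case of a ring of integers.

\subsection{CM points}\label{CM}

We recall the standard facts that we need; see \cite{Car}, \cite[\S\S1--2]{Nek}, and \cite{Zh}. Let $U=\widehat F^\times\prod_qU_q^0$, where $\prod_qU^0_q$ is a compact open subgroup of $\widehat B^\times$, and put $U_q=F_q^\times U_q^0$. The Shimura curve $X$ of level $U$ is a smooth projective connected curve over $F$, with
$$
X(\C)=B^\times\backslash\bigl((\C\smallsetminus\R)\times\widehat B^\times/U\bigr),
$$
together with cusps if $B=M_2(\Q)$. Its geometric components are permuted transitively by $\Gal(\bQ/F)$. Its Jacobian $J$ parametrizes divisor classes having degree zero on each geometric component. Let $h:J\to A$ be the quotient map.

Choose a point $\tau\in\C\smallsetminus\R$ fixed by $K^\times$. Its stabilizer in $B^\times$ is $K^\times$. For $b\in\widehat B^\times/U$, the CM point $x(b)=[\tau,b]$ is defined over $K^{\rm ab}$. With a suitable normalization of the Artin map, Shimura's reciprocity law reads
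\begin{equation}\label{recip}
\rec(t)\,x(b)=x(tb)\qquad(t\in\widehat K^\times).
\end{equation}

There is a finite set $\Sigma_0$ of primes of $F$, containing those above $p$ and those ramified in $K$, such that the following hold for every $q\notin\Sigma_0$.
\begin{itemize}
\item The set $B_q^\times/U_q$ is identified, compatibly with the action of $K_q^\times$, with the tree of homothety classes of $\O_{F,q}$-lattices in $K_q$. The trivial coset corresponds to $\O_{K,q}$.
\item The Hecke correspondence $T_q$ sends $x(b)$ to $\sum_{b'\sim_qb}x(b')$. Here $b'\sim_qb$ means that $b'$ and $b$ agree away from $q$ and are neighbours at $q$.
\item The variety $A$ has good reduction at $q$, and $T_q$ induces an $F$-endomorphism of $A$. On $A[p]$ we have the Eichler--Shimura relation
\begin{equation}\label{ES}
T_q={\rm Frob}_q+Nq\cdot{\rm Frob}_q^{-1}.
\end{equation}
\end{itemize}
The operators $T_q$ commute with $\Z[\mu_n]$: either this ring is $\Z$, or $A$ is an elliptic curve and the $T_q$ are integers.

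Fix a prime $\grr\notin\Sigma_0$ that is inert in $K$, and add it to $\Sigma_0$. We have $K_\grr^\times=F_\grr^\times\O_{K,\grr}^\times\subset U_\grr$. Let $\CB\subset\widehat B^\times/U$ be the set of elements with trivial component at $\grr$. This set is stable under $\widehat K^\times$, and is fixed pointwise by $K_\grr^\times$. By (\ref{recip}), the points $x(b)$ with $b\in\CB$ are defined over the maximal abelian extension $\Omega$ of $K$ in which $\grr\O_K$ splits completely.

Since $\Omega$ embeds in the local field $K_\grr$, the group $A(\Omega)_\tors$ is finite. Let $N$ be its order, and set
$$
H=A(\Omega)/A(\Omega)_\tors.
$$
This is a torsion-free $\Z[\mu_n]$-module, on which $\Gal(K^{\rm ab}/K)$ acts linearly. The quotient $H/\pi H$ is a vector space over $\F_p$.

By a {\it CM system} we mean a function $z:\CB\to H$ such that
\begin{equation}\label{system}
z(tb)=\rec(t)\,z(b)\qquad\text{and}\qquad\sum_{b'\sim_qb}z(b')=T_q\,z(b)
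\end{equation}
for all $b\in\CB$, $t\in\widehat K^\times$, and $q\notin\Sigma_0$.

\subsection{The criterion}

\begin{proposition}\label{crit}
Let $z$ be a CM system and let $b\in\CB$. Let $W=\prod_qW_q$ be an open subgroup of $\widehat\O_K^\times$ that fixes $b$, and let $L\subset K^{\rm ab}$ be the fixed field of $\rec(W)$. Let $d\in F^\times$, and let $q_1,\ldots,q_k\notin\Sigma_0$ be distinct primes of $F$. Suppose that:
\begin{itemize}
\item[\rm (a)] each $q_i$ splits in $K$, say as $\grq_i\bar\grq_i$;
\item[\rm (b)] the component of $b$ at each $q_i$ is trivial, and $W_{q_i}=\O_{K,q_i}^\times$;
\item[\rm (c)] $\chi_d$ is unramified at all finite primes not dividing $q_1\cdots q_k$.
\end{itemize}
Let $\sigma_i$ be the image under $\rec$ of a uniformizer at $\grq_i$, and put
$$
\theta=\prod_{i=1}^k\,(T_{q_i}-\sigma_i-\sigma_i^{-1}).
$$
Then the rank of $A^{(d)}(L)$ is at least the dimension of the subspace of $H/\pi H$ spanned by the $\Gal(K^{\rm ab}/K)$-conjugates of $\theta z(b)$.
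\end{proposition}

\begin{proof}
Write $\chi=\chi_d\circ\rec$, and let
$$
\Delta_i=(\O_K/q_i)^\times/(\O_F/q_i)^\times,\qquad\Delta=\Delta_1\times\cdots\times\Delta_k.
$$
We first check that $\chi$ defines a character of $\Delta$. Since $q_i\nmid n$, the restriction of $\chi$ to $\O_{K,q_i}^\times$ is
$$
u\longmapsto\Bigl(\frac{u}{\grq_i}\Bigr)_n^{m}\Bigl(\frac{u}{\bar\grq_i}\Bigr)_n^{m},\qquad m=\pm\,\ord_{q_i}(d).
$$
Let $u\in\O_{F,q_i}^\times$. If $n=2$, the two symbols are equal and have order dividing two. If $n>2$, they are exchanged by complex conjugation, which inverts $\mu_n$. In both cases their product is $1$, as required.

The neighbours of the lattice $\O_{K,q_i}$ correspond to the lines in $\O_K/q_i\cong(\O_F/q_i)^2$. The two coordinate axes give the lattices $\grq_i$ and $\bar\grq_i$, and the latter is homothetic to $\grq_i^{-1}$. The other $Nq_i-1$ lines are permuted simply transitively by $\Delta_i$. Let $b'\in\CB$ be obtained from $b$ by moving to one of these other neighbours at each $q_i$. Applying (\ref{system}) at $q_1,\ldots,q_k$ in turn gives
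\begin{equation}\label{trace}
\sum_{u\in\Delta}z(ub')=\theta z(b).
\end{equation}

Now define
$$
P=\sum_{u\in\Delta}[\chi(u)]^{-1}z(ub')\in H.
$$
Every value of $\chi$ is $1$ modulo $\pi$, so (\ref{trace}) yields
\begin{equation}\label{cong}
P\equiv\theta z(b)\pmod{\pi H}.
\end{equation}
Let $w\in W$, and write $w=w'w''$ with $w'$ supported at the $q_i$ and $w''$ supported away from them. Then $w''$ fixes $b'$, and $\chi(w'')=1$ by (c). Hence
$$
\rec(w)P=\sum_{u\in\Delta}[\chi(u)]^{-1}z(w'ub')=[\chi(w')]P=[\chi(w)]P.
$$
Thus $P$ lies in
$$
H_\chi=\{Q\in H:\ \sigma Q=[\chi_d(\sigma)]Q\text{ for all }\sigma\in\Gal(\bQ/L)\}.
$$
So do its conjugates, because $\Omega/K$ is abelian.

Elements of $H$ that are linearly independent in $H/\pi H$ are linearly independent over $\Z$. Indeed, as $H$ is torsion-free, any relation may be divided by $p$ until one of its coefficients is prime to $p$. By (\ref{cong}), the rank of $H_\chi$ is therefore at least the dimension in the statement.

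Finally, suppose that $\widetilde Q\in A(\Omega)$ represents an element of $H_\chi$. For $\sigma\in\Gal(\bQ/L)$, the point $\sigma\widetilde Q-[\chi_d(\sigma)]\widetilde Q$ lies in $A(\Omega)_\tors$. It follows that $N\widetilde Q\in A^{(d)}(L)$. Hence the rank of $A^{(d)}(L)$ is at least that of $H_\chi$.
\end{proof}

\section{Indivisibility of CM points}

In this section we construct a CM system to which Proposition~\ref{crit} applies for every number of primes $q_i$, and we deduce Theorem~\ref{group}.

\subsection{A primitive CM system}

Choose $c\geq1$ so that every element of $\O_F$ congruent to $1$ modulo $p^c$ is an $n$-th power in each completion of $F$ above $p$. Let $M$ be a finite Galois extension of $K$ that contains
\begin{itemize}
\item the field $F(A[p],\mu_p)$;
\item the ray class field of $F$ of modulus $p^c$;
\item the fields of definition of the geometric components of $X$.
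\end{itemize}

Given $r\geq1$, choose a rational prime $\ell>p^r$ that splits completely in $K$, and a prime $\lambda\notin\Sigma_0$ of $F$ above it. Then $K_\lambda=\Q_\ell\times\Q_\ell$. For $s\geq1$, put
$$
\gamma=(1+\ell^s,1)\in K_\lambda^\times,\qquad g=\rec(\gamma).
$$
By continuity of $\rec$, we may fix $s$ so large that $g$ is trivial on $M\cap K^{\rm ab}$. Then $x(b)$ and $x(\gamma b)=g\,x(b)$ lie on the same geometric component of $X$. We may therefore define
$$
y(b)=h\bigl((x(b))-(x(\gamma b))\bigr)\in H\qquad(b\in\CB).
$$
Left multiplication by $\gamma$ commutes with $\widehat K^\times$ and preserves the relations $\sim_q$. Hence $y$ is a CM system.

The next lemma adapts an argument of Nekov\'a\v r and Schappacher~\cite{NS}.

\begin{lemma}\label{nonzero}
The system $y$ is not identically zero.
\end{lemma}

\begin{proof}
For $m\geq s$, let $b_m\in\CB$ be trivial away from $\lambda$, with component at $\lambda$ the class of the lattice $\Z_\ell+\ell^m\O_{K,\lambda}$. The orbit of $b_m$ under the powers of $\gamma$ has $\ell^{m-s}$ elements.

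Suppose that $x(\gamma^ib_m)=x(b_m)$. Then $\gamma^ib_m=\alpha b_m$ for some $\alpha\in K^\times$. At every prime $q$, including $\lambda$, this forces $\alpha\in F_q^\times\O_{K,q}^\times$. So $\alpha/\bar\alpha$ is a unit of absolute value $1$ at every archimedean place, and hence is a root of unity. If $w_K$ is the number of roots of unity in $K$, there are thus at most $w_K$ possibilities for $\alpha$ modulo $F^\times$. It follows that the orbit of $x(b_m)$ under the powers of $g$ has at least $\ell^{m-s}/w_K$ elements.

The homomorphism $h$ is nonzero and is defined over $F$. It is therefore nonzero on the Jacobian of each geometric component $X'$ of $X$. Consequently there is a constant $C$ such that, for every $X'$ and every $x_0\in X'$, the fibres of the map
$$
X'\to A,\qquad x\mapsto h\bigl((x_0)-(x)\bigr),
$$
have at most $C$ points.

If $y(b_m)=0$, then a telescoping sum shows that $h\bigl((x(b_m))-(g^ix(b_m))\bigr)$ lies in $A(\Omega)_\tors$ for every $i$. The orbit of $x(b_m)$ then has at most $CN$ elements. This is impossible for large $m$.
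\end{proof}

\begin{lemma}\label{separated}
We have $\bigcap_{a\geq0}\pi^aH=0$.
\end{lemma}

\begin{proof}
Let $P\in A(\Omega)$ represent an element of the intersection. Choose a finite extension $L_0$ of $K$ in $\Omega$ with $P\in A(L_0)$. For each $a$, write $P=\pi^aQ+T$ with $Q\in A(\Omega)$ and $T\in A(\Omega)_\tors$. For $\sigma\in\Gal(\Omega/L_0)$, we have $\pi^a(\sigma Q-Q)=T-\sigma T$, so that $\sigma Q-Q$ is torsion. Therefore $NQ\in A(L_0)$, and $NP\in\pi^aA(L_0)$. This holds for all $a$, and $A(L_0)$ is finitely generated. Hence $P$ is torsion.
\end{proof}

\begin{proposition}\label{primitive}
There exist a CM system $z$ and an element $b\in\CB$ with the following property. For every $k\geq0$, the elements
$$
g^i\,(2-g-g^{-1})^k\,z(b),\qquad i\in\Z,
$$
span a subspace of $H/\pi H$ of dimension at least $r$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{nonzero} and~\ref{separated}, there is a largest $a\geq0$ such that $y(\CB)\subset\pi^aH$. Since $H$ is torsion-free, there is a unique function $z:\CB\to H$ with $y=\pi^az$, and it is again a CM system. Choose $b$ with $z(b)\notin\pi H$.

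The stabilizer of $b$ in $K_\lambda^\times$ is open, so $\gamma^{\ell^e}b=b$ for some $e\geq1$. Put
$$
\Phi(Y)=1+Y+\cdots+Y^{\ell^e-1}.
$$
The definition of $y$ gives $\Phi(g)y(b)=0$, and hence $\Phi(g)z(b)=0$. Let $V$ be the $\F_p[g]$-submodule of $H/\pi H$ generated by $z(b)$. It is nonzero and is killed by $\Phi(g)$.

The roots of $\Phi$ in $\overline\F_p$ are nontrivial roots of unity of $\ell$-power order. Any finite field containing one of them has more than $\ell>p^r$ elements. So every irreducible factor of $\Phi$ over $\F_p$ has degree at least $r$, and $\dim V\geq r$. Moreover, $\Phi(1)=\ell^e\neq0$ in $\F_p$. Therefore $2-g-g^{-1}=-g^{-1}(1-g)^2$ is invertible on $V$, and the span in the statement equals $V$ for every $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{group}}

Take $z$ and $b$ from Proposition~\ref{primitive}. Choose an open subgroup $W=\prod_qW_q\subset\widehat\O_K^\times$ fixing $b$, and let $L$ be the fixed field of $\rec(W)$. It is a finite abelian extension of $K$.

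Since $g$ is trivial on $L\cap M$, there is an element $\widetilde g\in\Gal(LM/K)$ that equals $g$ on $L$ and is trivial on $M$. This element is central. Call a prime $q\notin\Sigma_0$ of $F$ {\it good} if:
\begin{itemize}
\item the component of $b$ at $q$ is trivial, and $W_q=\O_{K,q}^\times$;
\item $q=\grq\bar\grq$ splits in $K$, and $\grq$ is unramified in $LM$ with Frobenius $\widetilde g$.
\end{itemize}
The first condition excludes finitely many primes. By the Chebotarev density theorem, the number of good primes of norm at most $Y$ is $\gg Y/\log Y$ for large $Y$.

A good prime $q$ splits completely in the ray class field of modulus $p^c$. It therefore has a generator $\varpi_q\equiv1\pmod{p^c}$. The units congruent to $1$ modulo $p^c$ have finite index in $\O_F^\times$. After multiplying by such a unit, we may assume that $\|\varpi_q\|\ll(Nq)^{1/\delta}$, where $\delta=[F:\Q]$. Let $\CP$ consist of one such generator for each good $q$. Then $\CP$ has $\gg T^\delta/\log T$ elements with $\|\varpi\|\leq T$.

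On the other hand, an element with $\|\varpi\|\leq T$ has norm at most $C_1T^\delta$, for some constant $C_1$. By Dirichlet's unit theorem and the prime ideal theorem, the number of all prime elements with $\|\varpi\|\leq T$ is
$$
\ll\sum_{Nq\leq C_1T^\delta}\Bigl(1+\log\frac{C_1T^\delta}{Nq}\Bigr)^{\delta-1}\ll\frac{T^\delta}{\log T}.
$$
Thus $\CP$ has positive upper density.

Now let $d=\prod_{i=1}^k\varpi_{q_i}^{m_i}$, where $q_1,\ldots,q_k$ are distinct good primes and $m_i\in\Z$. Then $d$ is an $n$-th power at the primes above $p$, and is a unit away from the $q_i$. So conditions (a)--(c) of Proposition~\ref{crit} hold.

It remains to compute $\theta z(b)$ modulo $\pi$. The Frobenius at $q_i$ is trivial on $A[p]$ and on $\mu_p$. By (\ref{ES}), the endomorphism $T_{q_i}-2$ kills $A[p]$, and so lies in $p\,\End_F(A)$. Hence $T_{q_i}$ acts as $2$ on $H/\pi H$. Furthermore, $z(b)$ and its conjugates are fixed by $\Gal(\bQ/L)$, so $\sigma_i+\sigma_i^{-1}$ acts on them as $g+g^{-1}$. We conclude that
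$$
\theta z(b)\equiv(2-g-g^{-1})^kz(b)\pmod{\pi H}.
$$
Propositions~\ref{crit} and~\ref{primitive} now give $\rk\,A^{(d)}(L)\geq r$.\qed

\section{Finding fibres: Proof of Theorem~\ref{main}}

We first check that the hypotheses of Theorem~\ref{main} supply an admissible abelian variety. We use the following standard consequence of the Jacquet--Langlands correspondence and of the description of the cohomology of Shimura curves \cite{Car,Nek,Zh}.

Let $\Pi$ be a cuspidal automorphic representation of $\GL_2$ over $F$, of parallel weight two and with trivial central character. If $[F:\Q]$ is even, suppose that $\Pi$ is special or supercuspidal at some finite prime $\grv$. Let $B$ be ramified exactly at all but one of the real places, and also at $\grv$ if $[F:\Q]$ is even. Then, for a suitable level $U$, the Jacobian $J$ has a nonzero Hecke-stable quotient $A_\Pi$ whose Tate module is, after extension of scalars, a sum of the Galois representations attached to the conjugates of $\Pi$. A totally imaginary quadratic extension of $F$ embeds in $B$ provided that, in the even case, $\grv$ does not split in it.

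\begin{lemma}\label{param}
Let $E$ and $n$ be as in Theorem~$\ref{main}$. Let $F_0$ be a totally real field, with $F_0=\Q$ in case {\rm (c)}. Then there exist a totally real field $F\supset F_0$ and an admissible $A/F$ such that $A_{\bQ}$ is isogenous to a power of $E$. If $n>2$, then $A_{\bQ}\cong E$.
\end{lemma}

\begin{proof}
Suppose first that $n>2$. Take $F=F_0$ and $K=F(\mu_n)$. Choose a prime $\grv\nmid6$ that is inert in $K$, and $\beta\in F$ with $\ord_\grv(\beta)=1$. Let $A$ be $y^2=x^3+\beta^2$ if $n=3$, and $y^2=x^3+\beta x$ if $n=4$. This curve has complex multiplication, so it is modular. Inertia at $\grv$ acts on its Tate module through two mutually inverse characters of order $n$. They are exchanged by Frobenius, because $N\grv\equiv-1\pmod n$. The associated $\Pi$ is therefore supercuspidal at $\grv$. By Faltings' isogeny theorem, $A$ is isogenous to a quotient of $A_\Pi$, and so is admissible.

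Now let $n=2$. In case (c), take $F=\Q$ and let $A$ be a model of $E$ over $\Q$; it is modular by~\cite{BCDT}. In case (b), let $A$ be a model of $E$ over $F_0(j(E))$. Every elliptic curve over a totally real field becomes modular over a finite totally real extension~\cite{Win}; let $F$ be such an extension. The associated $\Pi$ is special at any prime at which $j(E)$ is not integral. So $A$ is again admissible.

Finally, suppose that $n=2$ and that $E$ has complex multiplication by an order in the imaginary quadratic field $K_0$. Take $F=F_0$ and $K=FK_0$. Choose an algebraic Hecke character $\psi$ of $K$, whose infinity type is the CM type induced from $K_0$ and whose unitary normalization restricts on the id\`eles of $F$ to the quadratic character of $K/F$. Let $\grv$ be a large prime inert in $K$. We may multiply $\psi$ by a ring class character whose restriction to $\O_{K,\grv}^\times$ has order greater than two. The automorphic induction $\Pi$ of the resulting character has parallel weight two and trivial central character, and is supercuspidal at $\grv$. On an open subgroup of the Galois group, the Tate module of $A_\Pi$ is a sum of copies of that of $E$. By Faltings' theorem, $A=A_\Pi$ is geometrically isogenous to a power of $E$.
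\end{proof}

Next we locate values of $f$ in the group provided by Theorem~\ref{group}.

\begin{proposition}\label{values}
Let $\CP$ be a set of pairwise non-associate prime elements of $\O_F$, of positive upper density. Let $f\in F[t]$ be monic and split over $F$, of degree divisible by $n$. Then $f(t)\in\langle\CP\rangle\cdot F^{\times n}$ for infinitely many $t\in F$.
\end{proposition}

\begin{proof}
Write $f=\prod_{i=1}^k(t-e_i)^{m_i}$ with the $e_i$ distinct. If $k\leq1$, then $f$ is an $n$-th power and there is nothing to prove. Otherwise, choose an integer $D\geq1$ with $De_i\in\O_F$ for all $i$. By Theorem~\ref{const}, there exist $u\in\O_F$ and $v\geq1$ such that
$$
\varpi_i=u-vDe_i\in\CP\qquad(i=1,\ldots,k).
$$
For $t=u/(vD)$, we then have
$$
f(t)=(vD)^{-\deg f}\prod_{i=1}^k\varpi_i^{m_i}\in\langle\CP\rangle\cdot F^{\times n}.
$$
The value $t$ determines the ratio $\varpi_1/\varpi_2=(t-e_1)/(t-e_2)$. Since $\varpi_1$ and $\varpi_2$ are non-associate primes, $t$ determines the ideal $(\varpi_1)$. Removing finitely many elements from $\CP$ does not change its upper density. We may therefore repeat the construction to obtain infinitely many distinct $t$.
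\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}:}
After a change of coordinate in ${\rm PGL}_2(\Q)$, we may assume that the fibre at infinity is smooth. The generic fibre of $S$ is then $E^{(f)}$, with $f$ as in (\ref{fdef}). Apply Lemma~\ref{param} with $F_0=\Q(e_1,\ldots,e_k)$ to obtain $F$ and $A$. Given $r\geq1$, apply Theorem~\ref{group} with $r\dim A$ in place of $r$ to obtain $L$ and $\CP$. By Proposition~\ref{values},
$$
\rk\,A^{(f(t))}(L)\geq r\dim A
$$
for infinitely many $t\in F$.

Enlarge $L$ so that the surface $S$, its identification with (\ref{models}), and the isogeny between $A$ and $E^{\dim A}$ are all defined over $L$. This isogeny commutes with $\mu_n$. That is clear for $n=2$; for $n>2$ it is an isomorphism, which we use to define the action of $\mu_n$ on $A$. So $A^{(f(t))}$ is isogenous over $L$ to $(S_t)^{\dim A}$, and (\ref{precise}) follows.

A fibre of positive rank is contained in the Zariski closure of $S(L)$. This closure therefore contains infinitely many fibres, and so equals $S$.\qed

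\noindent{\bf Proof of Corollary~\ref{arr}:}
Let $F_0$ contain the coefficients of the $\ell_i$. Choose $F$, $L$, and $\CP$ as in the preceding proof, with $r=1$. Fix a vector $P\in F^m$ at which none of the linear parts of the $\ell_i$ vanishes, and let $\kappa\in F^\times$ be the product of their values at $P$. Adjoin $\sqrt\kappa$ to $L$.

For each $Q\in F^m$, the restriction of $\ell_1\cdots\ell_{2k}$ to the line $s\mapsto Q+sP$ is $\kappa$ times a monic split polynomial of degree $2k$. By Proposition~\ref{values}, infinitely many points of this line have fibres of positive rank over $L$. The field $L$ does not depend on $Q$, and the union of these lines is Zariski dense in the base. Hence the $L$-points are Zariski dense.\qed

\begin{remark}\label{limits}{\em
Each restriction in Theorem~\ref{main} enters at a definite step. The congruence (\ref{cong}) requires $n$ to be a prime power, since $1-\zeta_6$ is a unit. Conditions (a)--(c) are used only in Lemma~\ref{param}. They may be replaced by the assumption that $E$ has a modular model over a totally real field of odd degree containing the $e_i$. Finally, the twisting parameter must lie in a totally real field for the construction of CM points to apply, and $f$ must split over that field for Theorem~\ref{const} to apply. For an irreducible $f\in\Q[t]$ of large degree with non-real roots, we do not know how to find infinitely many values in $\langle\CP\rangle\cdot F^{\times n}$.}
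\end{remark}

\end{document}
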